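# Frozen corners of Alternating Sign Matrices, Pfaffians and the Tracy–Widom distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alternating Sign Matrices with a rectangle of zeros in one corner are studied through the inhomogeneous six-vertex model at a cubic root of unity. Their partition function is obtained from its recurrence relations and rewritten as a Fredholm Pfaffian. For a square corner, this proves the determinant formula conjectured by Colomo and Pronko. For general rectangles, it shows that the frozen boundary of a uniformly random matrix has GUE Tracy–Widom fluctuations at every point of the arctic curve other than the contact points.

## 1. Introduction

A large, uniformly random Alternating Sign Matrix (ASM) vanishes near its four corners. The boundary of these frozen regions concentrates on the arctic curve predicted by Colomo and Pronko [CP2], as was proved by Aggarwal [Agg]; see also [BO] for the limit shape. Its fluctuations are expected to follow the GUE Tracy–Widom law [TW]. This is known for the 2-enumeration, which is a free fermion model [Joh]. For the uniform measure, Ayyer, Chhita and Johansson [ACJ] proved that the *maximum* of the top path has GOE fluctuations.

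The fluctuations at a given point are governed by the probability that a corner rectangle is frozen. A multiple integral for it was found in [CP1]. For a square corner, Colomo and Pronko conjectured a determinant formula and derived the Tracy–Widom law on the diagonal from that conjecture [CP3, CP4]. Fischer and Reibnegger recently reformulated the conjecture [FR]; we know of no proof. We prove it here, as a special case of a formula for all rectangles, and we establish the Tracy–Widom law along the whole arc.

Our method is the one used by Zinn-Justin [ZJ] for the loop model with mixed boundaries, which goes back to [Kor, Kup, DFZJ]. One introduces spectral parameters, bounds the degree, and identifies a polynomial by its recurrence relations. In [ZJ] the answer at a cubic root of unity is a product of two characters. Here it is a sum of such products. Each product turns out to be a Pfaffian, and this makes the asymptotic analysis possible.

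Sect. 2 defines the model and recalls the results we use. Sect. 3 solves the recurrence relations of the frozen corner. Sect. 4 takes the homogeneous limit and proves the Pfaffian formula (Theorem 1) and the Colomo–Pronko conjecture (Theorem 2). Sect. 5 contains the Tracy–Widom limit (Theorem 3), and Sect. 6 some final comments.

## 2. Definition of the model

An ASM of size $n$ is an $n\times n$ matrix with entries $0,\pm1$, in which the nonzero entries of each row and column alternate in sign and sum to $1$. Let $A_n$ be their number, with $A_0=1$, and put $c_n=A_n/A_{n-1}$. Let $P_n(r,s)$ be the proportion of ASMs whose entries $(i,j)$ vanish for all $i\le r$, $j\le s$.

Throughout, $\omega=e^{2\pi i/3}$ and $\Delta(t)=\prod_{l<m}(t_l-t_m)$. Attach parameters $x_i$ to the rows and $y_j$ to the columns, and let $\zeta$ be the list of all $2n$ of them. Set
$$a(x,y)=\frac{x-\omega y}{1-\omega},\qquad b(x,y)=\frac{x-\omega^2y}{1-\omega^2},\qquad m(x,y)=ab=\frac{x^2+xy+y^2}{3}.$$
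An entry $1$ has weight $1$, and an entry $-1$ at $(i,j)$ has weight $x_iy_j$. A zero at $(i,j)$ has weight $a(x_i,y_j)$ if the sum of the entries to its left equals the sum of those above it, and $b(x_i,y_j)$ otherwise. These are six-vertex weights, and they all equal $1$ at $\zeta=(1,\dots,1)$.

The weighted sum $Z_n$ over all ASMs is given by the Izergin–Korepin formula [Kor, Ize]
$$Z_n=3^{n(n-1)/2}\,\frac{\prod_{i,j}m(x_i,y_j)}{\Delta(x)\Delta(y)}\det\frac1{m(x_i,y_j)}.\tag{2.1}$$
Stroganov and Okada [Str, Ok2] showed that $S_n=3^{n(n-1)/2}Z_n$ is a Schur function of all $2n$ parameters:
$$S_n(\zeta)=\det(\zeta_l^{\,p})/\Delta(\zeta),\tag{2.2}$$
where $p$ runs in decreasing order over the integers in $[0,3n-2]$ with $p\not\equiv2 \pmod 3$. It has degree $n-1$ in each variable, $S_0=1$, and
$$S_n(u,\omega u,\xi_1,\dots,\xi_{2n-2})=\prod_l(\xi_l-\omega^2u)\;S_{n-1}(\xi).\tag{2.3}$$

Finally, let $g_n(z)$ be the average of $z^{j-1}$ over ASMs of size $n$, where $j$ is the position of the $1$ in the first row. It is palindromic, and $g_n(0)=1/c_n$. The refined ASM theorem [Zei] says that
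$$[z^j]\,g_n(z)\ \propto\ \frac{(n+j-1)!\,(2n-j-2)!}{j!\,(n-j-1)!},\qquad 0\le j\le n-1.\tag{2.4}$$

## 3. The frozen corner and its polynomial solution

### 3.1. Recurrence relations

For $0\le r,s\le n$, let $F_n^{r,s}$ be $3^{n(n-1)/2}$ times the weighted sum over ASMs with a vanishing $r\times s$ corner. Then $F_n^{0,s}=S_n$. For $r\ge1$ the following properties hold.

**(a)** $F_n^{r,s}$ is a polynomial of degree at most $n-1$ in $x_1$, because the first row contains no $-1$.

**(b)** It vanishes at $x_1=\omega y_j$ for $j\le s$, because the entry $(1,j)$ has weight $a$.

**(c)** At $y_j=\omega x_1$ with $j>s$, it equals $\prod_\xi(\xi-\omega^2x_1)\,F_{n-1}^{r-1,s}$. Here $\xi$ runs over the other $2n-2$ parameters, which are also the arguments of $F_{n-1}^{r-1,s}$.

To see (c), note that the Yang–Baxter equation exchanges two adjacent columns without affecting the others. So $F_n^{r,s}$ is symmetric in $y_{s+1},\dots,y_n$, and we may take $j=n$. As $b(x_1,y_n)=0$, the entry $(1,n)$ must be $1$. The remaining entries of the first row and last column are then zeros of weight $a$, and their product gives the stated factor.

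Properties (b) and (c) prescribe $n$ values in $x_1$. By induction on $r$, (a)–(c) therefore determine $F_n^{r,s}$.

### 3.2. Polynomial solution

Let $I\subset\{1,\dots,r\}$ and $J\subset\{1,\dots,s\}$ both have $k$ elements, and let $I',J'$ be their complements in these two sets. Write $\zeta^{I,J}$ for $\zeta$ with $x_I$ and $y_J$ deleted. Define
$$\begin{aligned}
T_{I,J}={}&(-1)^k\omega^{k(k-1)/2}\,S_k(x_I,\omega^2y_J)\,S_{n-k}(\zeta^{I,J})\\
&\times\prod_{i>r}\prod_{j\in J}(x_i-\omega^2y_j)\ \prod_{j>s}\prod_{i\in I}(y_j-\omega x_i)\\
&\times\prod_{i'\in I'}\Big[\prod_{j\in J}(x_{i'}-\omega y_j)\prod_{i\in I}\frac{x_{i'}-\omega x_i}{x_{i'}-x_i}\Big]\\
&\times\prod_{j'\in J'}\Big[\prod_{i\in I}(y_{j'}-\omega^2x_i)\prod_{j\in J}\frac{y_{j'}-\omega^2y_j}{y_{j'}-y_j}\Big].
\end{aligned}\tag{3.1}$$

**Proposition 1.** *One has $F_n^{r,s}=\sum_{I,J}T_{I,J}$.*

*Proof.* For $r=0$ the sum is $S_n$. For $r\ge1$ we check (a)–(c).

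(a) The sum is symmetric in $x_1,\dots,x_r$ with at most simple poles at $x_i=x_{i'}$, so it has no such poles. The degree of a term in $x_1$ is at most $(k-1)+(n-s)+(s-k)$ if $1\in I$, and at most $(n-k-1)+k$ otherwise. Both numbers equal $n-1$.

(c) Put $y_j=\omega x_1$ with $j>s$. The terms with $1\in I$ vanish. In the others, (2.3) extracts from $S_{n-k}$ the required factors for the parameters outside $x_I,y_J$. The explicit factors containing $x_1$ or $y_j$ supply the rest:
$$\prod_{i\in I}\omega(x_1-\omega x_i)\prod_{l\in J}(x_1-\omega y_l)=\prod_{i\in I}(x_i-\omega^2x_1)\prod_{l\in J}(y_l-\omega^2x_1).$$
What remains is $T_{I,J}$ in size $n-1$.

(b) Put $y_j=t$ and $x_1=\omega t$, with $j\le s$. A term vanishes if exactly one of $1\in I$, $j\in J$ holds. Pair the remaining terms as $T_{I,J}$ and $T_{I\cup\{1\},J\cup\{j\}}$, with $1\notin I$ and $j\notin J$. Apply (2.3) to $S_{n-k}$ in the first and to $S_{k+1}$ in the second. Each becomes a multiple of
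$$\prod_{i\in I}(x_i-t)\prod_{l\in J}(y_l-\omega t)\prod_\xi(\xi-\omega^2t)\times\big(T_{I,J}\text{ with }x_1,y_j\text{ deleted}\big),$$
where $\xi$ runs over the parameters other than $x_1,y_j,x_I,y_J$. The multiple is $1$ for the first term. For the second it is $-\omega^k\cdot\omega^{2k}=-1$, the factor $-\omega^k$ coming from the prefactor and $\omega^{2k}$ from $S_{k+1}$. The two terms cancel. ∎

*Example.* For $n=2$ and $r=s=1$ the sum is
$$S_2-(x_2-\omega^2y_1)(y_2-\omega x_1)=3\,a(x_1,y_1)\,a(x_2,y_2),$$
which is three times the weight of the antidiagonal matrix.

### 3.3. Pfaffian form

Take $\zeta$ generic and set $Q_k(t)=S_{n+k}(\zeta,t)/S_n(\zeta)$, where $t=(t_1,\dots,t_{2k})$. For $\epsilon=0,1$, add to $t^{3n+\epsilon}$ the combination of the monomials of (2.2) that makes it vanish at all the $\zeta_l$. Divide the result by $\prod_l(t-\zeta_l)$ and call the quotient $p_\epsilon(t)$. Column operations make the determinant for $S_{n+k}$ block triangular, and give
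$$\Delta(t)\,Q_k(t)=\det\big[t_l^{3j}p_1(t_l),\ t_l^{3j}p_0(t_l)\big]_{1\le l\le2k;\ j=k-1,\dots,0}.\tag{3.2}$$

We now use Okada's identity [Ok1] (see also [IOTZ]). With $V(\alpha)=\det[u_l^j\alpha_l,\ u_l^j]_{1\le l\le 2k;\ j=k-1,\dots,0}$, it reads
$$\operatorname{Pf}\Big[\frac{(\alpha_l-\alpha_m)(\beta_l-\beta_m)}{u_l-u_m}\Big]_{1\le l,m\le2k}=\frac{V(\alpha)V(\beta)}{\Delta(u)}.$$
Choose $u_l=t_l^3$, $\alpha_l=p_1(t_l)/p_0(t_l)$ and $\beta_l=t_l'$, where $t_l'^3=t_l^3$. By (2.2) and (3.2),
$$\operatorname{Pf}\kappa=Q_k(t)\,S_k(t')\,\frac{\Delta(t)\Delta(t')}{\Delta(t^3)},\qquad \kappa_{lm}=Q_1(t_l,t_m)\frac{(t_l-t_m)(t'_l-t'_m)}{t_l^3-t_m^3}.\tag{3.3}$$

We apply this with
$$t=(\omega^2x_I,\omega y_J),\qquad t'=(x_I,\omega^2y_J),\qquad t''=(\omega x_I,\omega^2y_J).$$
Using (2.3) $2k$ times removes each $t_l$ together with its partner in $\zeta$:
$$S_{n+k}(\zeta,t)=S_{n-k}(\zeta^{I,J})\,\frac{\Delta(t^3)}{\Delta(t'')}\prod_{\xi\in\zeta^{I,J}}\prod_l(\xi-t''_l).\tag{3.4}$$
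Introduce the functions
$$X(x)=\prod_{i\le r}\frac1{x_i-x}\prod_{i>r}\frac1{x_i-\omega x}\prod_{j\le s}\frac{y_j-\omega^2x}{y_j-\omega x},$$
$$Y(y)=\prod_{j\le s}\frac1{y_j-y}\prod_{j>s}\frac1{y_j-\omega^2y}\prod_{i\le r}\frac{x_i-\omega y}{x_i-\omega^2y},$$
and put $\mathcal R_{I,J}=\prod_{i\in I}\operatorname{Res}_{x_i}X\,\prod_{j\in J}\operatorname{Res}_{y_j}Y$. Also write $\delta_0=\Delta(x_I)\Delta(y_J)$ and $\Pi_\epsilon=\prod_{i\in I,j\in J}(x_i-\omega^\epsilon y_j)$.

The last three lines of (3.1), divided by the double product in (3.4), equal $\omega^{-k^2}\delta_0^2\,\Pi_2^2\,\Pi_1^{-2}\,\mathcal R_{I,J}$. Moreover,
$$\Delta(t)=\omega^{2k^2}\delta_0\Pi_2,\qquad\Delta(t')=\omega^{k(k-1)}\delta_0\Pi_2,\qquad\Delta(t'')=\omega^{k^2}\delta_0\Pi_1,$$
and Cauchy's determinant is $\det[1/(x_i-\omega y_j)]=(-\omega)^{k(k-1)/2}\delta_0/\Pi_1$. Combining these with (3.3) and (3.4), we obtain
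$$\frac{T_{I,J}}{S_n(\zeta)}=(-\omega)^k(-1)^{k(k-1)/2}\,\det\Big[\frac1{x_i-\omega y_j}\Big]_{i\in I,j\in J}\ \operatorname{Pf}\kappa\ \ \mathcal R_{I,J}.\tag{3.5}$$
The entries of $\kappa$ are of three kinds:
$$\kappa(x,x')=\frac{\omega^2(x-x')\,Q_1(\omega^2x,\omega^2x')}{x^2+xx'+x'^2},\qquad \kappa(y,y')=\frac{(y-y')\,Q_1(\omega y,\omega y')}{y^2+yy'+y'^2},$$
$$\kappa(x,y)=\frac{\omega^2(x-\omega^2y)\,Q_1(\omega^2x,\omega y)}{(x-y)(x-\omega y)}.\tag{3.6}$$

## 4. Enumeration at the homogeneous point

### 4.1. Refined enumerations

We change variables by
$$x=\frac{1+\omega z}{e},\quad e=1+\omega^2z,\qquad\qquad y=\frac{1+\omega^2w}{\bar e},\quad\bar e=1+\omega w.$$
Put $\theta=\omega-\omega^2$ and $d(z,z')=(1-z+zz')(1-z'+zz')$. Direct computation gives
$$\begin{gathered}
x-\omega y=\frac{(1-\omega)(1-z-w)}{e\bar e},\quad x-\omega^2y=\frac{(1-\omega^2)(1-zw)}{e\bar e},\quad x-y=\frac{\theta(z+w-zw)}{e\bar e},\\
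x-x'=\frac{\theta(z-z')}{ee'},\quad m(x,x')=\frac{d(z,z')}{(ee')^2},\quad a(\omega^2x,1)=-\frac\omega e,\quad b(\omega^2x,1)=-\frac{\omega z}e.
\end{gathered}\tag{4.1}$$
The second line has an analogue for $y,y'$, obtained by exchanging $\omega\leftrightarrow\omega^2$ and $a\leftrightarrow b$.

Define a symmetric polynomial $R_n$ by
$$Z_{n+1}(\omega^2x,\omega^2x',1,\dots,1)=A_n\,(\omega^2/ee')^n\,R_n(z,z').$$
For $n\ge1$, assign the two free parameters to the first and last rows. Then $A_nR_n$ counts ASMs of size $n+1$ by the number of zeros to the right of the $1$ in the first row, and to the left of the $1$ in the last row. In particular
$$R_n(z,0)=g_n(z),\qquad R_n(z,1)=c_{n+1}g_{n+1}(z),\qquad R_n(z,z')=(zz')^nR_n(1/z,1/z').$$
Also $R_0=1$. We set $\tilde R_n(z,w)=w^nR_n(z,1/w)$.

The next relations are essentially known [Str, Beh]; we derive them in our normalization.

**Lemma 1.** *For $n\ge1$,*
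$$(z-z')R_n=c_{n+1}\big[z(1-z')g_n(z)g_{n+1}(z')-z'(1-z)g_n(z')g_{n+1}(z)\big],\tag{4.2}$$
$$(1-zw)\tilde R_n=c_{n+1}\big[z(1-w)g_n(z)g_{n+1}(w)+w(1-z)g_n(w)g_{n+1}(z)\big],\tag{4.3}$$
$$(1-z)(1-z')R_n+zz'R_{n-1}=c_n\,d(z,z')\,g_n(z)g_n(z'),\tag{4.4}$$
$$(1-z)(1-w)\tilde R_n-zw\tilde R_{n-1}=c_n(1-z-w)(z+w-zw)\,g_n(z)g_n(w).\tag{4.5}$$

*Proof.* By (3.2) with $k=1$, the function $(t-t')Q_1(t,t')$ is a $2\times2$ determinant, so it satisfies the three-term Plücker relation. This survives the homogeneous limit and the change of variables. The relation for $(z-z')R_n(z,z')$ at the four points $z,z',0,1$ is (4.2).

Next apply the Desnanot–Jacobi identity to (2.1) in size $n+1$. With omitted arguments equal to $1$, it gives
$$\tfrac13(t-1)(t'-1)A_{n-1}Z_{n+1}(t,t')=m(t,1)\,m(t',1)\,A_nZ_n(t,t')-m(t,t')\,Z_n(t)Z_n(t').$$
For $t=\omega^2x$ and $t'=\omega^2x'$ this is (4.4). The substitution $z'=1/w$ yields (4.3) and (4.5). ∎

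By induction on $n$, (4.4) and (4.5) imply
$$\begin{gathered}R_n=z^n\ \text{ on }\ 1-z+zz'=0,\\ \tilde R_n=1\ \text{ on }\ z+w=1,\qquad\tilde R_n=(zw)^n\ \text{ on }\ z+w=zw.\end{gathered}\tag{4.6}$$

### 4.2. Rectangular corners

Define two kernels, both holomorphic at the origin by (4.6):
$$K(z,w)=\frac{(1-zw)\big(\tilde R_n(z,w)-(zw)^n\big)}{(1-z-w)(z+w-zw)},\qquad L(z,z')=\frac{(z-z')R_n(z,z')}{d(z,z')}.$$
They are explicit by (2.4), (4.2) and (4.3).

**Theorem 1.** *For $1\le r,s\le n$,*
$$P_n(r,s)=\sum_{k\ge0}\frac{(-1)^{k(k+1)/2}}{k!^2}\oint\det\Big[\frac1{1-z_i-w_j}\Big]\operatorname{Pf}\begin{pmatrix}L(z_i,z_j)&K(z_i,w_j)\\-K(z_j,w_i)&-L(w_i,w_j)\end{pmatrix}\prod_{i=1}^k\frac{(1-z_i)^s(1-w_i)^r}{z_i^{\,r}\,w_i^{\,s}}\frac{dz_i\,dw_i}{(2\pi i)^2}.\tag{4.7}$$
*Here $1\le i,j\le k$, and all contours are small circles around $0$. The terms with $k>\min(r,s)$ vanish.*

*Proof.* Take $\zeta$ generic and close to $(1,\dots,1)$. The sum of (3.5) over $|I|=|J|=k$ is $1/k!^2$ times a $2k$-fold contour integral, with $\mathcal R_{I,J}$ replaced by $\prod X\prod Y$. The $y$ variables run over a small circle around $1$, and the $x$ variables over a much larger, but still small, circle.

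Indeed, repeated residues are killed by the Cauchy determinant. The denominator $x-y$ in (3.6) contributes nothing: the $y$ integrations are done first and do not enclose this pole, and the resulting pole at $x=y_j$ is cancelled because (2.3) gives
$$Q_1(\omega^2y_j,\omega y_j)=\prod_l(\zeta_l-y_j)=0.$$

We may now set $\zeta=(1,\dots,1)$ in the integrand. By (4.1),
$$X(x)Y(y)=3^{-n}(e\bar e)^n\frac{(1-z)^s(1-w)^r}{z^rw^s},\qquad\frac{-\omega\,dx\,dy}{x-\omega y}=\frac{\mu\,dz\,dw}{e\bar e\,(1-z-w)},\qquad\mu=\frac{-3\omega}{1-\omega}.$$
The three values of $Q_1$ in (3.6) become, in order,
$$3^n\omega^{2n}(ee')^{-n}R_n(z,z'),\qquad3^n\omega^n(\bar e\bar e')^{-n}R_n(w,w'),\qquad3^n(e\bar e)^{-n}\tilde R_n(z,w).$$

Each term of the Pfaffian has as many $xx$ entries as $yy$ entries. Hence all powers of $3^n$, $\omega^n$, $e$ and $\bar e$ cancel. The constant left by an $xy$ entry is $-1/\mu$, and that left by an $xx$ entry together with a $yy$ entry is $\omega^2/3=-1/\mu^2$. Together with the factor $\mu^k$, these constants produce the signs in (4.7).

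This proves (4.7) with $\tilde R_n$ in place of $\tilde R_n-(zw)^n$, the $w$ circles being much smaller than the $z$ circles. The term $(zw)^n$ cancels the pole at $w=0$, so inserting it does not change the integral. After that, the ratio of the radii is irrelevant. ∎

*Example.* For $n=3$ and $r=s=2$, the series is $1-\frac87+\frac17=0$. For $n=5$, $r=3$, $s=2$, it is $1-\frac{459}{429}+\frac{44}{429}=\frac{14}{429}$. This is correct, since the matrices being counted consist of two antidiagonal blocks, and $A_3A_2=14$.

### 4.3. Square corners

For $1\le i\le s$, let
$$\varphi_i(z)=\frac{(1-z)^{i-1}}{z^i}\,g_{n-s+i}(z),\qquad f_i^\pm(z)=\big(1\pm(-1)^iz\big)\varphi_i(z).$$
The following statement is the conjecture of [CP4].

**Theorem 2.** *The number of ASMs of size $n$ with an $s\times s$ corner of zeros is $A_n\det(1-M)$, where*
$$M_{ij}=\frac{A_{n-s+j}}{A_{n-s+j-1}}\oint\!\!\oint\frac{f_i^+(z)f_j^-(w)}{1-z-w}\frac{dz\,dw}{(2\pi i)^2},\qquad1\le i,j\le s.$$

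*Proof.* Put $\chi(z)=((1-z)/z)^s$. Write $\equiv$ for equality up to terms that are regular at $0$ in one of the two variables. Iterating (4.5) and (4.4) gives
$$K(z,w)\chi(z)\chi(w)\equiv(1-zw)\sum_{i=1}^sc_{n-s+i}\,\varphi_i(z)\varphi_i(w),$$
$$L(z,w)\chi(z)\chi(w)\equiv(z-w)\sum_{i=1}^s(-1)^{s-i}c_{n-s+i}\,\varphi_i(z)\varphi_i(w).$$
Therefore
$$\sum_ic_{n-s+i}\,f_i^+(z)f_i^-(w)\equiv\big(K+(-1)^sL\big)\chi(z)\chi(w).\tag{4.8}$$

Let $\mathsf K$ and $\mathsf L$ be the $s\times s$ matrices of double residues at $0$ of $K\chi\chi\,z^pw^q$ and $L\chi\chi\,z^pw^q$, for $0\le p,q<s$. Let $\mathsf C_{pq}=\binom{p+q}p$ be the Taylor coefficients of $1/(1-z-w)$. The matrices $\mathsf K$ and $\mathsf C$ are symmetric, and $\mathsf L$ is antisymmetric.

Expanding the determinant in (4.7) by the Cauchy–Binet formula gives
$$P_n(s,s)=\sum_T\operatorname{Pf}\mathcal C_T\,\operatorname{Pf}\mathcal K_T,\qquad\mathcal C=\begin{pmatrix}0&-\mathsf C\\\mathsf C&0\end{pmatrix},\quad\mathcal K=\begin{pmatrix}\mathsf L&\mathsf K\\-\mathsf K&-\mathsf L\end{pmatrix},$$
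where $T$ runs over the even subsets of the $2s$ indices. By the standard expansion of a Fredholm Pfaffian, the square of this sum is
$$\det(1-\mathcal C\mathcal K)=\det\big(1-\mathsf C(\mathsf K+\mathsf L)\big)\,\det\big(1-\mathsf C(\mathsf K-\mathsf L)\big).$$
The two factors are equal by transposition. To fix the sign of the square root, replace $\mathsf C$ by $\lambda\mathsf C$ and compare constant terms in $\lambda$. We find $P_n(s,s)=\det(1-\mathsf C(\mathsf K\pm\mathsf L))$. By (4.8) and the identity $\det(1-UV)=\det(1-VU)$, this is $\det(1-M)$. ∎

*Example.* For $n=4$ and $s=2$, one finds $M=\begin{pmatrix}2/7&2/7\\1/2&2/3\end{pmatrix}$ and $42\det(1-M)=4$.

## 5. Large size limit

Let $D(z)=\sqrt{1-z+z^2}$ on the open unit disc, with $D(0)=1$. Fix $z_0\in(0,1)$ and put
$$w_0=1-z_0,\quad D_0=D(z_0),\quad\rho=1-\frac{1+w_0}{2D_0},\quad\sigma=1-\frac{1+z_0}{2D_0},\quad\gamma=\frac3{8z_0w_0D_0^3}.$$
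As $z_0$ varies, $(\rho,\sigma)$ describes the arctic curve $4\rho(1-\rho)+4\sigma(1-\sigma)+4\rho\sigma=1$ between the contact points $(0,\frac12)$ and $(\frac12,0)$. Note that $0<\rho,\sigma<\frac12$.

Let $F_2(\tau)=\det(1-K_{\rm Ai})_{L^2(\tau,\infty)}$ be the GUE Tracy–Widom distribution function.

**Theorem 3.** *Suppose that $r-\rho n$ and $s-\sigma n$ are $O(n^{1/3})$, and that*
$$(\gamma n)^{-1/3}\Big(\frac{r-\rho n}{z_0}+\frac{s-\sigma n}{w_0}\Big)\longrightarrow\tau.$$
*Then $P_n(r,s)\to F_2(-\tau)$.*

We prove this by steepest descent in (4.7). Below, $n$ is large, and $c,C$ denote positive constants independent of $n$ and $k$.

### 5.1. Growth of the kernels

Set $\Lambda(z)=\int_{1/2}^zdu/(1+D(u))$. Since $D(1-u)=D(u)$ on $(0,1)$, we have $\Lambda(z_0)+\Lambda(w_0)=0$.

**Lemma 2.** *The functions $R_n(z,z')e^{-n\Lambda(z)-n\Lambda(z')}$ and $\tilde R_n(z,w)e^{-n\Lambda(z)-n\Lambda(w)}$ are bounded uniformly in $n$ on compact subsets of the open unit bidisc.*

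*Proof.* We first show that all zeros of $g_n$ lie on the unit circle. By (2.4) and the beta integral,
$$g_n(z)=\Big(\frac{z-1}{2i}\Big)^{n-1}\,\mathbb E\big[(\xi+iT)^{n-1}\big],\qquad\xi=i\,\frac{z+1}{z-1},$$
where $T$ has density proportional to $(1-T^2)^{n-1}$ on $[-1,1]$. The expectation equals $\phi(\partial_\xi)\xi^{n-1}$, where
$$\phi(\lambda)=\mathbb E\,e^{i\lambda T}\propto\lambda^{1/2-n}J_{n-1/2}(\lambda).$$
This Bessel function is a product $\prod_l(1-\lambda^2/j_l^2)$ with real $j_l$. Each operator $1\pm\partial_\xi/j_l$ preserves polynomials with only real zeros. So all zeros in $\xi$ are real, which means $|z|=1$.

It follows that $h=g_n'/(ng_n)$ and $h'$ are locally bounded in the disc, uniformly in $n$. Formula (2.4) also gives the differential equation
$$z(1-z)g_n''-2(n-1+z)g_n'+n(n-1)g_n=0.$$
Dividing by $n^2g_n$ yields $(1-z(1-z)h)^2=D^2+O(1/n)$, locally uniformly. Since $D$ does not vanish, we can take the square root, and the sign is fixed at $z=0$. The maximum principle then gives $h=1/(1+D)+O(1/n)$. Therefore
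$$g_n(z)=g_n(\tfrac12)\,e^{n\Lambda(z)+O(1)}.$$

At $z=w=\frac12$, (4.3) and (4.6) give $c_{n+1}g_n(\frac12)g_{n+1}(\frac12)=\frac32$. The lemma now follows from (4.2) and (4.3), using the maximum principle to divide by $z-z'$. ∎

### 5.2. Choice of contours

Put $\delta=(\gamma n)^{-1/3}$ and
$$U(z)=e^{n(\Lambda(z)-\Lambda(z_0))}\Big(\frac{1-z}{w_0}\Big)^s\Big(\frac{z_0}z\Big)^r.$$
Define $V(w)$ in the same way, with $z_0\leftrightarrow w_0$ and $r\leftrightarrow s$.

**Lemma 3.** *One has $U(z_0-\delta u)\to e^{u^3/3+\tau u}$ locally uniformly in $u$. Moreover, there is $\varepsilon>0$ such that, for $z=(z_0-\delta)e^{i\alpha}$,*
$$|U(z)|\le Ce^{-c(\alpha/\delta)^2}\quad(|\alpha|\le\varepsilon),\qquad|U(z)|\le e^{-cn}\quad(\varepsilon\le|\alpha|\le\pi).$$
*The same statements hold for $V$, with $w_0$ in place of $z_0$.*

*Proof.* Let $\Phi=\Lambda+\sigma\log(1-z)-\rho\log z$ and $\ell(z)=(1-\rho)(1-z)+(1-\sigma)z$. Then $z(1-z)\Phi'=\ell-D$ and $\ell^2-D^2=-\nu(z-z_0)^2$, with $\nu=3/(4D_0^2)$. Hence
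$$z\Phi'(z)=-\nu\,\frac{(z-z_0)^2}z\,H(z),\qquad H(z)=\frac z{(1-z)(\ell+D)}.$$
In particular $\Phi(z)-\Phi(z_0)=-\frac\gamma3(z-z_0)^3+O((z-z_0)^4)$, which gives the limit.

We claim that $\operatorname{Im}H>0$ in the upper half-disc. There $v=z+1/z$ has negative imaginary part, and
$$1/H=(1-\rho)(v-2)+(1-\sigma)(1-z)+(1-z)D/z.$$
The first two terms have negative imaginary part. The third is never real, because its square $(v-1)(v-2)$ is never a nonnegative real number. It behaves like $1/z$ near $0$, so its imaginary part is negative too. This proves the claim.

On the circle $z=\varrho e^{i\alpha}$ we have
$$\partial_\alpha\operatorname{Re}\Phi=\nu\Big[\Big(\big(\varrho+\tfrac{z_0^2}\varrho\big)\cos\alpha-2z_0\Big)\operatorname{Im}H-\big(\tfrac{z_0^2}\varrho-\varrho\big)\sin\alpha\,\operatorname{Re}H\Big].$$
For $\varrho=z_0$ this is negative on $(0,\pi)$. By continuity in $\varrho$, the second bound follows.

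For $\varrho=z_0-\delta$ and $0\le\alpha\le\varepsilon$, we have $\operatorname{Re}H\ge c$ and $0\le\operatorname{Im}H\le C\alpha$. The derivative is then at most $C\delta^2\alpha-c\delta\alpha$, so
$$n\big(\operatorname{Re}\Phi(z)-\Phi(z_0)\big)\le C-c(\alpha/\delta)^2.$$
The deviations $r-\rho n$ and $s-\sigma n$ contribute only a factor $e^{O(1+|\alpha|/\delta)}$. This gives the first bound. ∎

We want to move the contours in (4.7) to $|z|=z_0-\delta$ and $|w|=w_0-\delta$. The Cauchy determinant and $K$ are holomorphic for $|z|+|w|<1$, but $L$ may have poles in the way. Write
$$K=\frac{\tilde R_n-(zw)^n}{1-z-w}+\frac{\tilde R_n-(zw)^n}{z+w-zw},\qquad L=\frac{R_n}{1-z+zz'}-\frac{R_n}{1-z'+zz'}.\tag{5.1}$$
If $z_0<\frac12$, the denominators of $L$ have modulus at least $\frac14$ for $|z|,|z'|\le z_0$, and nothing needs to be done. If $z_0\ge\frac12$, we replace $L$ in the $z$ block by
$$\frac{R_n-z^n}{1-z+zz'}-\frac{R_n-z'^n}{1-z'+zz'},\tag{5.2}$$
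which is a polynomial by (4.6). This does not change (4.7). Indeed, each variable occurs in a single entry of each term of the Pfaffian, and $z^n$ cancels its pole at $0$. We treat the $w$ block in the same way according to the value of $w_0$. The contours can then be moved.

### 5.3. The limit

Since $\Lambda(z_0)+\Lambda(w_0)=0$,
$$\frac{(1-z)^s(1-w)^r}{z^rw^s}=U(z)e^{-n\Lambda(z)}\cdot V(w)e^{-n\Lambda(w)}.$$
Absorb these factors into the rows and columns of the Pfaffian. We estimate the resulting entries on the new contours.

First, the monomials subtracted in (5.1) and (5.2) are exponentially small. The term $(zw)^n$ contributes at most $e^{o(n)}$ times the $n$-th power of
$$z_0^{1-\rho}w_0^{1-\sigma}(1+z_0)^\sigma(1+w_0)^\rho<z_0^{1-2\rho}w_0^{1-2\sigma}<1.$$
Here we used $(1+z_0)w_0<1$ and $(1+w_0)z_0<1$.

The terms $z^n$ and $z'^n$ occur only when $z_0\ge\frac12$, so that $\Lambda(z_0)\ge0$. They contribute at most $e^{o(n)}$ times the $n$-th power of $z_0\big((1+z_0)/w_0\big)^{2\sigma}$. To see that this number is less than $1$, note that $2D_0\ge\sqrt3$ and $2D_0\ge1+z_0$, whence
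$$\sigma=\frac{3w_0^2}{2D_0(2D_0+1+z_0)}\le\frac{\sqrt3\,w_0^2}{2(1+z_0)}.$$
As $\log t\le t/2$ for all $t>0$, we get $2\sigma\log\big((1+z_0)/w_0\big)<w_0<-\log z_0$, as required. The $w$ block is symmetric.

Next consider the denominators. On the contours, $|1-z-w|\ge2\delta$. The other denominators are bounded away from zero when both variables are near their critical points $z_0$ or $w_0$.

Elsewhere, one of the factors $U,V$ is exponentially small, and division costs at most a factor $O(n)$. This is clear if the denominator has modulus at least $1/n$. If it is smaller, the quotient is still a polynomial, and the denominator is affine in one variable with slope bounded away from zero. We then apply the maximum principle in that variable on a disc of radius $O(1/n)$, on which our bounds for the numerator change only by a bounded factor.

Put $W(z)=|U(z)|+e^{-cn}$ and $W(w)=|V(w)|+e^{-cn}$, with $c$ small enough. By Lemmas 2 and 3 and the preceding estimates:

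- each entry of the Pfaffian is at most $C\delta^{-1}$ times the product of the $W$'s of its two variables;
- each entry of the Cauchy determinant is at most $\delta^{-1}$;
- the integral of $W$ along its contour, with respect to arc length, is at most $C\delta$.

Hadamard's inequality then bounds the $k$-th term of (4.7) by $C^kk^k/k!^2$, uniformly in $n$. We may therefore take the limit term by term, and under the integral sign.

Put $z=z_0-\delta u$ and $w=w_0-\delta u'$. The function $\tilde R_ne^{-n\Lambda(z)-n\Lambda(w)}$ is holomorphic and uniformly bounded near $(z_0,w_0)$, where it equals $1$ by (4.6). So it tends to $1$ for fixed $u,u'$. Consequently $\delta$ times a mixed entry tends to
$$\frac{e^{u^3/3+\tau u}\,e^{u'^3/3+\tau u'}}{u+u'},$$
while $\delta$ times an entry of either diagonal block tends to $0$. The Pfaffian degenerates to $(-1)^{k(k-1)/2}$ times a determinant, and
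$$P_n(r,s)\longrightarrow\sum_{k\ge0}\frac{(-1)^k}{k!^2}\int_{(1+i\mathbb R)^{2k}}\det\Big[\frac1{u_i+u'_j}\Big]^2\prod_{i=1}^ke^{(u_i^3+u_i'^3)/3+\tau(u_i+u_i')}\frac{du_i\,du'_i}{(2\pi i)^2}.$$

Finally, the Airy kernel has the representation
$$K_{\rm Ai}(\xi,\eta)=\iint_{(1+i\mathbb R)^2}\frac{e^{u^3/3-\xi u+u'^3/3-\eta u'}}{u+u'}\frac{du\,du'}{(2\pi i)^2}.$$
Insert it into the Fredholm series on $(-\tau,\infty)$, integrate over the real variables, and symmetrize in the $u'_j$. The result is the series above, which therefore equals $F_2(-\tau)$. This proves Theorem 3. ∎

## 6. Comments and conclusion

### 6.1. Position of the frozen boundary

Let $N_n$ be the largest $s$ for which the $\lfloor\rho n\rfloor\times s$ corner of a uniform ASM vanishes. Theorem 3 says that
$$\frac{\sigma n-N_n}{w_0(\gamma n)^{1/3}}$$
converges in law to the GUE Tracy–Widom distribution. The location of the arctic curve is not an input of the proof; it arises from the double critical point of $\Phi$.

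On the diagonal, $z_0=\frac12$ and $\rho=\sigma=1-\frac{\sqrt3}2$. The side $s_n$ of the largest frozen square thus satisfies
$$2^{4/3}\,3^{1/6}\,n^{-1/3}\Big(\big(1-\tfrac{\sqrt3}2\big)n-s_n\Big)\ \Longrightarrow\ F_2,$$
which is the law that Colomo and Pronko obtained conditionally on their conjecture.

### 6.2. Other shapes and prospects

At finite $n$ the diagonal blocks $L$ contribute to (4.7), and they account for the signs $(-1)^i$ in Theorem 2. They disappear in the scaling limit, which is how a Pfaffian formula leads to the GUE law.

We have treated one rectangle at a time. Convergence of the frozen boundary to the Airy process, conjectured in [ACJ], concerns unions of rectangles and is not proved here. For such shapes, the freezing argument of Sect. 3.1 no longer supplies enough interpolation points.

## References

- [ACJ] A. Ayyer, S. Chhita and K. Johansson, *GOE fluctuations for the maximum of the top path in alternating sign matrices*, Duke Math. J. 172 (2023).
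- [Agg] A. Aggarwal, *Arctic boundaries of the ice model on three-bundle domains*, Invent. Math. 220 (2020).
- [Beh] R. E. Behrend, *Multiply-refined enumeration of alternating sign matrices*, Adv. Math. 245 (2013).
- [BO] A. Bufetov and E. Obukhov, *The limit shape of uniform alternating sign matrices*, arXiv:2612.02173.
- [CP1] F. Colomo and A. G. Pronko, *Emptiness formation probability in the domain-wall six-vertex model*, Nucl. Phys. B 798 (2008).
- [CP2] F. Colomo and A. G. Pronko, *The limit shape of large alternating sign matrices*, SIAM J. Discrete Math. 24 (2010).
- [CP3] F. Colomo and A. G. Pronko, *Evaluation of integrals for the emptiness formation probability in the square-ice model*, Nucl. Phys. B 1004 (2024).
- [CP4] F. Colomo and A. G. Pronko, *Frozen-corner enumeration of Alternating Sign Matrices*, preprint (2025).
- [DFZJ] P. Di Francesco and P. Zinn-Justin, *Around the Razumov–Stroganov conjecture: proof of a multi-parameter sum rule*, Electron. J. Combin. 12 (2005), R6.
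- [FR] I. Fischer and M. Reibnegger, *A new antisymmetrizer-to-determinant formula and a conjecture of Colomo and Pronko*, arXiv:2608.24548.
- [IOTZ] M. Ishikawa, S. Okada, H. Tagawa and J. Zeng, *Generalizations of Cauchy's determinant and Schur's Pfaffian*, Adv. Appl. Math. 36 (2006).
- [Ize] A. G. Izergin, *Partition function of the six-vertex model in a finite volume*, Sov. Phys. Dokl. 32 (1987).
- [Joh] K. Johansson, *The arctic circle boundary and the Airy process*, Ann. Probab. 33 (2005).
- [Kor] V. Korepin, *Calculation of norms of Bethe wave functions*, Commun. Math. Phys. 86 (1982).
- [Kup] G. Kuperberg, *Another proof of the alternating-sign matrix conjecture*, Int. Math. Res. Not. (1996).
- [Ok1] S. Okada, *Applications of minor summation formulas to rectangular-shaped representations of classical groups*, J. Algebra 205 (1998).
- [Ok2] S. Okada, *Enumeration of symmetry classes of alternating sign matrices and characters of classical groups*, J. Algebraic Combin. 23 (2006).
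- [Str] Yu. G. Stroganov, *Izergin–Korepin determinant at a third root of unity*, Theor. Math. Phys. 146 (2006).
- [TW] C. A. Tracy and H. Widom, *Level-spacing distributions and the Airy kernel*, Commun. Math. Phys. 159 (1994).
- [Zei] D. Zeilberger, *Proof of the refined alternating sign matrix conjecture*, New York J. Math. 2 (1996).
- [ZJ] P. Zinn-Justin, *Loop model with mixed boundary conditions, qKZ equation and Alternating Sign Matrices*, arXiv:math-ph/0610067.
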